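# Faster high-precision evaluation of the gamma and zeta functions at arbitrary complex points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every $\varepsilon>0$, the gamma function can be evaluated to $p$ bits at an arbitrary complex point in $O(p^{4/3+\varepsilon})$ bit operations. This improves the exponent $3/2$ obtained by P. Borwein in 1987 and answers a question of Johansson. We also evaluate the Riemann zeta function and Dirichlet $L$-functions at an arbitrary complex point in $O(p^{13/7+\varepsilon})$ bit operations, where the best proved exponent was $2$. In particular, each zero of $\zeta$ can be computed in subquadratic time. The method resembles Harvey's subquadratic algorithm for Bernoulli numbers: evaluations of one integer polynomial that belong to many different moduli are moved into a common ring and done together.

## 1. Introduction

Time means bit operations on a deterministic multitape Turing machine. Put $\mathbb D_p=2^{-p}\mathbb Z[i]$. To compute a complex number *to $p$ bits* means to output a dyadic Gaussian rational within $2^{-p}$ of it.

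### 1.1. Previous results

Elementary functions can be computed to $p$ bits in time $p^{1+o(1)}$ [BZ10]. The same is true of $\Gamma(z)$ for fixed algebraic $z$. For arbitrary $z$, the best known bound is $p^{3/2+o(1)}$, due to P. Borwein [Bor87]; see also Chudnovsky and Chudnovsky [CC88]. Johansson [Joh21a, Open problem 8.3] asks:

> Is $O(p^{3/2})$ the best possible complexity for computing the gamma function to $p$-bit accuracy at a generic point?

The exponent $3/2$ is still the one recorded in [Joh26, §5.1].

For $\zeta(s)$ and Dirichlet $L$-functions, Johansson [Joh21b, Joh26] obtains $p^{3/2+o(1)}$ when $s$ is algebraic. For arbitrary $s$, the best proved bound is $p^{2+o(1)}$, by Euler–Maclaurin summation or the methods of [BBC00]. Borwein and Borwein [BB88] stated the exponent $3/2$ for arbitrary $s$, but gave no algorithm achieving it. That claim is regarded as erroneous; see [Joh21b, §1] and [Joh26, footnote 1].

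These bounds concern high precision. Riemann–Siegel methods address the different problem of large height at low precision.

### 1.2. New results

**Theorem 1.** Fix $\varepsilon>0$. Given $p\ge2$ and $z\in\mathbb D_p$ with $|z|\le p$ and $z\notin\{0,-1,-2,\dots\}$, one can compute $\Gamma(z)$ to $p$ bits in time $O(p^{4/3+\varepsilon})$. The same bound holds for relative error $2^{-p}$.

**Theorem 2.** Fix $\varepsilon>0$ and a Dirichlet character $\chi$. Given $p\ge2$ and $s\in\mathbb D_p$ with $|s|\le p$, where $s$ is not a pole, one can compute $L(s,\chi)$ to $p$ bits in time $O(p^{13/7+\varepsilon})$. In particular, this holds for $\zeta(s)$.

No precomputation is assumed. On a compact set without poles, only the first $p+O(1)$ bits of the argument matter, so both theorems apply to arbitrary complex arguments.

**Corollary 3.** On a fixed compact set without poles, each fixed derivative of $\Gamma$ and each fixed polygamma function can be computed to $p$ bits in time $O(p^{4/3+\varepsilon})$, and each fixed derivative of $L(s,\chi)$ in time $O(p^{13/7+\varepsilon})$. Each fixed zero of $\zeta(s)$ or $L(s,\chi)$ can be computed to $p$ bits in time $O(p^{13/7+\varepsilon})$.

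The main tool is an evaluation theorem for polynomials whose coefficients may be much shorter than the working precision. Logarithms are to base $2$.

**Theorem 4.** Fix $\nu\ge1$ and $\varepsilon>0$. Let $m,h,T\ge1$, $R\ge2$ and $P\ge h+m\log R$ be integers. Let $f\in\mathbb Z[Y_1,\dots,Y_\nu]$ have degree at most $m$ in each variable and coefficients of absolute value at most $2^h$. Given $T$ points of $\mathbb D_P^\nu$ whose coordinates have modulus at most $R$, one can compute the values of $f$ at all of them to $P$ bits in time
$$O\big((m^\nu h+TP)^{1+\varepsilon}\big).$$

Earlier bounds for numerical multipoint evaluation [KS13, Mor21, GHHKS23] have $m^\nu P$ in place of $m^\nu h$, because they charge the full precision to every coefficient. The improvement matters even for $T=1$. For example, Theorem 4 evaluates a polynomial of degree $p$ with coefficients $\pm1$ at one $p$-bit point of the unit disc in time $O(p^{1+\varepsilon})$.

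### 1.3. The method and related work

Harvey [Har14] expresses the $n$th Bernoulli number, modulo many prime powers, through values of a single integer polynomial. Its degree and coefficient length are both about $m$. Since the polynomial does not depend on the modulus, he moves the evaluations for different moduli into one ring and performs them in one batch. The cost $m^2$ of handling the polynomial is then paid only once. The total is about $m^2+n^2/m$, which gives $n^{4/3+o(1)}$.

The gamma function similarly reduces to about $p/m$ values, at precision about $p$, of integer polynomials with degree and coefficient length about $m$. Ordinary multipoint evaluation costs about $mp+p^2/m$, which gives Borwein's bound. Smith [Smi01] and Johansson [Joh14] exploit the shortness of the coefficients in practice, but without improving the exponent.

We split each high-precision evaluation into many low-precision evaluations belonging to different moduli, and pool these, in a step that resembles Harvey's. This replaces $mp$ by $m^2$.

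To do so we use three devices of Kedlaya and Umans [KU11]: inverse Kronecker substitution, composition by evaluation and interpolation, and tabulation modulo small primes. Their algorithm was analysed for Turing machines in [HL20], and was combined with rounding for numerical evaluation in [GHHKS23]. We prove what we need from it below.

### 1.4. Standard tools

The notation $\tilde O$ suppresses a fixed power of the logarithm of the size parameters. Implied constants, including that power, may depend on anything declared fixed. Since $\varepsilon$ is arbitrary, we rescale it and absorb logarithms without comment.

The following operations take softly linear time [GG13, Chapters 8–10; BZ10]:

- integer and floating-point arithmetic, and multiplication of dense integer polynomials;
- univariate multipoint evaluation and interpolation over a prime field;
- reduction of an integer modulo many primes, and Chinese remaindering;
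- computation of $\pi$ and of elementary functions.

We rearrange arrays by attaching indices to their entries and merge sorting, so random access is never needed. The primes up to $X$ can be listed in time $\tilde O(X)$. By Chebyshev's estimates, the product of the primes in $(X,2X]$ is $2^{\Omega(X)}$.

## 2. Polynomials with short coefficients at long arguments

**Lemma 5** (Kedlaya–Umans). Fix $k$. Let $r$ be prime, let $D\ge2$, and let $F\in\mathbb F_r[X_1,\dots,X_k]$ have degree less than $D$ in each variable. Then $F$ can be evaluated at $K$ points in time $\tilde O(D^{k+2}+DK)$, where $\tilde O$ hides a power of $\log(DKr)$.

*Proof.* Lift the coefficients and coordinates to integers in $[0,r)$. The lifted values lie in $[0,D^kr^{kD})$. They are therefore determined by their residues modulo the primes $\ell\le\Lambda$, for some $\Lambda$ with $D\le\Lambda=O(D\log r)$.

For each such $\ell$, tabulate the lifted polynomial on all of $\mathbb F_\ell^k$ by substituting for one variable at a time. Each of the $k$ stages produces at most $\Lambda^k$ entries, and each entry is a Horner evaluation of length $D$. The table thus costs $\tilde O(D\Lambda^k)=\tilde O(D^{k+1})$.

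Reduce the $K$ points modulo $\ell$ and look up their values by sorting them together with the table. Summed over all $\ell$, the cost so far is $\tilde O(D^{k+2}+DK)$. Chinese remaindering and reduction modulo $r$ cost a further $\tilde O(D)$ per point. ∎

The next proposition is the pooling step. In its bound, the number of coefficients $D^k$ is multiplied only by the coefficient length $h$.

**Proposition 6.** Fix $k$. Let $D\ge2$ and $W\ge h\ge1$. Let $F\in\mathbb Z[X_1,\dots,X_k]$ have degree less than $D$ in each variable and coefficients of absolute value at most $2^h$. Suppose we are given $T$ points of $\mathbb Z[i]^k$, all of whose real and imaginary parts have absolute value less than $2^W$. Then the exact values of $F$ at these points can be computed in time
$$\tilde O(D^{k+3}h+D^4TW),$$
where $\tilde O$ hides a power of $\log(DTW)$.

*Proof.* First suppose that the points lie in $\mathbb Z^k$. Put $J=\lceil W/h\rceil$, so that $Jh\le2W$.

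For each point $a=(a_1,\dots,a_k)$, cut the binary expansion of $a_j$ into blocks of $h$ bits. This gives $g_j\in\mathbb Z[t]$ with
$$a_j=g_j(2^h),\qquad \deg g_j<J,$$
and with coefficients of absolute value less than $2^h$. Define
$$G_a(t)=F(g_1(t),\dots,g_k(t)).$$
Then $F(a)=G_a(2^h)$, and $\deg G_a<E$, where $E=kDJ$. The sum of the absolute values of the coefficients of $G_a$ is at most
$$D^k2^h(J2^h)^{kD}<2^{H-1}$$
for a suitable integer $H=O(D(h+\log J))$. Thus
$$H=\tilde O(Dh),\qquad EH=\tilde O(D^2W).$$

Take $X=O(E+H)$ with $X\ge E$, large enough that the primes in $(X,2X]$ have product exceeding $2^H$. Select primes from this interval until their product first exceeds $2^H$. There are $O(H)$ selected primes, and they are the same for all points. Now proceed as follows.

1. Reduce $F$ and all the $g_j$ modulo every selected prime $r$.
2. For each $r$ and each point $a$, compute $(g_1(\tau),\dots,g_k(\tau))\in\mathbb F_r^k$ for $\tau=0,\dots,E-1$.
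3. For each $r$, evaluate $F$ at all $TE$ resulting points by **one** application of Lemma 5.
4. Interpolate each $G_a$ modulo each $r$. The nodes are distinct because $r>E$.
5. Recover each $G_a\in\mathbb Z[t]$ by Chinese remaindering, and compute $G_a(2^h)$ by a balanced tree of shifts and additions.

Step 1 costs $\tilde O((D^k+TJ)H)$. Steps 2, 4 and 5, together with the choice of primes, cost $\tilde O(TEH)$. Step 3 costs
$$\tilde O\big(H(D^{k+2}+DTE)\big)=\tilde O(D^{k+3}h+D^3TW),$$
which dominates the other bounds.

Now let $a=u+iv$ with $u,v\in\mathbb Z^k$, and put $\Phi(Z)=F(u+Zv)\in\mathbb Z[Z]$. Its coefficients have absolute value at most
$$D^k2^h2^{(W+1)kD}<2^{W'-1}$$
for a suitable $W'=O(DW)$. They are therefore the balanced base-$2^{W'}$ digits of the integer $F(u+2^{W'}v)$. Compute these $T$ integers by the first case, with $O(DW)$ in place of $W$. Then read off each $\Phi$ and return $\Phi(i)$. ∎

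*Proof of Theorem 4.* Fix an integer $\kappa\ge8/\varepsilon$, and put
$$D=\lceil(m+1)^{1/\kappa}\rceil,\qquad k=\nu\kappa.$$
Then $m<D^\kappa=O(m)$. Write each exponent occurring in $f$ in base $D$. This gives a polynomial $F$ in the $k$ variables $X_{j,l}$, for $1\le j\le\nu$ and $0\le l<\kappa$. It has the same nonzero coefficients as $f$, has degree less than $D$ in each variable, and satisfies
$$f(y)=F(z),\qquad z_{j,l}=y_j^{D^l}.$$

For each input point we have $|z_{j,l}|\le R^{D^l}=2^{O(P)}$. Let $W=CP$, with $C$ a large integer constant. By repeated squaring at precision $O(P)$, compute $\tilde z_{j,l}\in\mathbb D_W$ with $|\tilde z_{j,l}-z_{j,l}|\le2^{-W}$. This costs $\tilde O(TP)$ in total.

On the segment from $z$ to $\tilde z$ we have $|X_{j,l}|\le(2R)^{D^l}$. Every first partial derivative of $F$ is bounded there by
$$D^{k+1}2^h(2R)^{\nu m}=2^{O(P)},$$
independently of $C$. Hence $|F(\tilde z)-f(y)|\le2^{-P-1}$ if $C$ is large enough.

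To compute $F(\tilde z)$, put $F^*(X_0,X)=X_0^{kD}F(X/X_0)$. This integer polynomial has $k+1$ variables, degree $O(D)$ in each, and the same nonzero coefficients as $F$. Moreover,
$$F(\tilde z)=2^{-WkD}F^*(2^W,2^W\tilde z).$$
The arguments of $F^*$ are Gaussian integers of $O(P)$ bits. Proposition 6 gives all $T$ values exactly in time
$$\tilde O(D^{k+4}h+D^4TP)=\tilde O\big(D^4(m^\nu h+TP)\big).$$
Since $D^4=O(m^{4/\kappa})=O(P^{\varepsilon/2})$, rounding these values completes the proof. ∎

## 3. The incomplete gamma series

Write $(a)_n=a(a+1)\cdots(a+n-1)$. For $a\notin\{0,-1,-2,\dots\}$, define
$$S(a,x)=\sum_{n\ge0}\frac{x^n}{(a)_{n+1}}.$$

**Proposition 7.** Fix $\varepsilon>0$. Let $p\ge2$, and let $a\in\mathbb D_p\setminus\{0,-1,-2,\dots\}$ satisfy $|a|\le p$. Then $|S(a,x)|\le2^{O(p\log p)}$ for $0<x\le p$, and the following hold.

**(i)** If $x=u/v\le p$ with positive integers $u,v\le p^2$, then $S(a,x)$ can be computed to $p$ bits in time $O(p^{4/3+\varepsilon})$.

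**(ii)** If $1\le T\le p$ and $x_1,\dots,x_T\in\mathbb D_p\cap(0,p]$, then all the $S(a,x_j)$ can be computed to $p$ bits in total time $O(T^{3/4}p^{3/2+\varepsilon})$.

*Proof.* **Truncation.** Each of the numbers $a,a+1,a+2,\dots$ is a nonzero element of $\mathbb D_p$, so it has modulus at least $2^{-p}$. At most two of them have modulus less than $1$, and at most one has modulus less than $1/2$. Hence
$$\Big|\prod_{j\in\mathcal J}(a+j)\Big|\ge2^{-p-1}\quad\text{for every finite }\mathcal J\subset\mathbb Z_{\ge0}.\tag{1}$$

The $n$th term of $S(a,x)$ therefore has modulus at most $2^{p+1}p^n$. For $n>3p$ we have $|a+n|\ge2p$, so each such term is at most half the preceding one in modulus. This proves the bound on $|S|$. It also shows that, for $N\ge3p$, the terms with $n\ge N$ contribute at most $2^{p+2}p^{3p}2^{3p-N}$. This is at most $2^{-p-1}$ when
$$N\ge N_0:=\lceil3p\log p\rceil+5p+3.$$

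**Blocks.** Let $1\le m\le p$ be a block length, to be chosen later. Put $I=\lceil N_0/m\rceil$ and $N=Im=O(p\log p)$. Define
$$U(Y)=(Y)_m,\qquad V_m(X,Y)=\sum_{j=0}^{m-1}X^j\,(Y+j+1)_{m-1-j}.$$
Both polynomials have nonnegative integer coefficients. Setting $Y=1$ shows that each coefficient is at most $m!$.

Put $y_b=a+bm$. For $0\le j<m$ we have
$$\frac1{(a)_{bm+j+1}}=\frac{(y_b+j+1)_{m-1-j}}{U(y_0)U(y_1)\cdots U(y_b)}.$$
Consequently
$$\sum_{n=0}^{N-1}\frac{x^n}{(a)_{n+1}}=\sum_{b=0}^{I-1}w_b\,V_m(x,y_b),\qquad w_b=\frac{x^{bm}}{U(y_0)\cdots U(y_b)}.\tag{2}$$
The polynomials $U$ and $V_m$ depend on neither $a$ nor $b$.

**Precision.** Put $R=N+p$ and $P=\lceil CN\log N\rceil=\tilde O(p)$, with $C$ a large constant. Suppose that all $U(y_b)$ and $V_m(x,y_b)$ are known to $P$ bits. By (1), each $U(y_b)$ is then known with relative error at most $2^{p+1-P}$.

Compute $w_0=1/U(y_0)$ and $w_b=w_{b-1}x^m/U(y_b)$ in $P$-bit floating-point arithmetic. Each $w_b$ is obtained with relative error $O(N2^{p-P})$. We also have
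$$|w_b|\le2^{p+1}p^N,\qquad |V_m(x,y_b)|\le mR^m.$$
So (2) is obtained with absolute error at most $2^{O(N\log N)-P}$, with an absolute implied constant. For large $C$ this is at most $2^{-p-1}$. This stage costs $\tilde O(IP)=\tilde O(p^2/m)$ for each $x$.

It remains to compute the polynomial values. All the polynomials below have coefficient length $h=O(m\log p)$, and all arguments lie in $\mathbb D_P$ and have modulus at most $R$. Thus Theorem 4 applies when $C$ is large.

**Case (i).** Let $\hat V_j(Y)=v^jV_j(u/v,Y)$, with $\hat V_0=0$. The identity $V_{j+1}=(Y+j)V_j+X^j$ gives
$$\begin{pmatrix}\hat V_{j+1}\\u^{j+1}\end{pmatrix}=\begin{pmatrix}v(Y+j)&v\\0&u\end{pmatrix}\begin{pmatrix}\hat V_j\\u^j\end{pmatrix}.$$
A product of $d$ of these matrices, with indices $j<m$, has degree at most $d$ and integer coefficients of $O(d\log p)$ bits. A balanced product tree therefore computes $\hat V_m$ in time $\tilde O(m^2)$. The same holds for $U$.

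Apply Theorem 4 with $\nu=1$ to $U$ and to $\hat V_m$ at the $I$ points $y_b$, and divide the values of $\hat V_m$ by $v^m$. The total time is
$$O\big(p^\varepsilon(m^2+p^2/m)\big).$$
Take $m=\lceil p^{2/3}\rceil$.

**Case (ii).** Compute the polynomials $(Y+j+1)_{m-1-j}$ for $j=m-1,\dots,0$, each from the previous one by multiplication by a linear factor. This gives $V_m$, and then $U$, in time $\tilde O(m^3)$.

Evaluate $U$ as before. Apply Theorem 4 with $\nu=2$ to $V_m$ at all $TI$ points $(x_j,y_b)$ together. The total time is
$$O\big(p^\varepsilon(m^3+Tp^2/m)\big).$$
Take $m=\lceil(Tp^2)^{1/4}\rceil$, which is at most $p$. ∎

## 4. The gamma function

For $x>0$ let $\Gamma(a,x)=\int_x^\infty t^{a-1}e^{-t}\,dt$. We use the classical identity
$$\Gamma(a)=x^ae^{-x}S(a,x)+\Gamma(a,x),\qquad a\notin\{0,-1,-2,\dots\}.\tag{3}$$
For $\operatorname{Re}a>0$ it follows by repeated integration by parts in $\int_0^xt^{a-1}e^{-t}\,dt$. It extends to the other $a$ by analytic continuation.

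If $|a|\le p$ and $t\ge1/p$, then
$$|t^{a-1}|e^{-t/2}\le p^{p+1}.\tag{4}$$
Indeed, for $t\le1$ the left side is at most $t^{-p-1}$. For $t\ge1$ it is at most $t^pe^{-t/2}\le(2p/e)^p$. It follows that, for $|a|\le p$ and $x\ge1/p$,
$$|\Gamma(a,x)|\le2p^{p+1}e^{-x/2},\qquad \Big|\frac{\partial}{\partial x}\Gamma(a,x)\Big|\le p^{p+1}.\tag{5}$$

We also use the standard growth bounds for two entire functions [Dav00, Chapters 10–12]. For fixed $\chi$ and $\rho\ge2$,
$$\max_{|s|\le\rho}\frac1{|\Gamma(s)|}\le2^{O(\rho\log\rho)},\qquad \max_{|s|\le\rho}|(s-1)L(s,\chi)|\le2^{O(\rho\log\rho)}.\tag{6}$$

*Proof of Theorem 1.* Put $x=p'=\lceil Cp\log p\rceil$. If the constant $C$ is large, then $p'\ge p+2$, and (4) and (5) give
$$|\Gamma(z,x)|\le2^{-p-2},\qquad |x^ze^{-x}|\le1.$$

Proposition 7(i), with $p'$ in place of $p$, computes $S(z,x)$ to $p'$ bits in time $O(p^{4/3+\varepsilon})$. Since $|S(z,x)|\le2^{\tilde O(p)}$, it suffices to compute $x^ze^{-x}$ to $\tilde O(p)$ bits, which takes time $\tilde O(p)$. By (3), the product of the two approximations is within $2^{-p}$ of $\Gamma(z)$.

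By (6), $|\Gamma(z)|\ge2^{-O(p\log p)}$. Running the algorithm at precision $O(p\log p)$ therefore gives relative error at most $2^{-p}$. ∎

**Corollary 8.** Statements (i) and (ii) of Proposition 7 hold with $\Gamma(a,x)$ in place of $S(a,x)$, provided that all the arguments $x$ are at least $1/p$.

*Proof.* Use (3), computing $\Gamma(a)$ once by Theorem 1. For $1/p\le x\le p$ we have $|x^ae^{-x}|\le p^p$, so it suffices to apply Proposition 7 at precision $O(p\log p)$. The elementary factors cost $\tilde O(p)$ each, which is within both bounds. ∎

## 5. Zeta and Dirichlet $L$-functions

Let $\chi$ be primitive modulo $q$, with $\chi(-1)=(-1)^\delta$ and $\delta\in\{0,1\}$. Put
$$a=\frac{s+\delta}2,\qquad a'=\frac{1-s+\delta}2,\qquad \omega=\frac1{i^\delta\sqrt q}\sum_{n=1}^q\chi(n)e^{2\pi in/q}.$$
We use Riemann's theta splitting in the form stated in [Joh21b, equation (2)]. For every $\alpha>0$ and $s\notin\mathbb Z$,
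$$\begin{aligned}\Gamma(a)L(s,\chi)=\Pi(s)&+\sum_{n\ge1}\chi(n)n^{-s}\,\Gamma\Big(a,\frac{\pi\alpha n^2}q\Big)\\&+\omega\Big(\frac\pi q\Big)^{s-1/2}\sum_{n\ge1}\bar\chi(n)n^{s-1}\,\Gamma\Big(a',\frac{\pi n^2}{\alpha q}\Big).\end{aligned}\tag{7}$$
Here $\Pi(s)=0$ if $q>1$, while for $q=1$,
$$\Pi(s)=\pi^{s/2}\Big(\frac{\alpha^{(s-1)/2}}{s-1}-\frac{\alpha^{s/2}}s\Big).$$

The two scales $\pi\alpha/q$ and $\pi/(\alpha q)$ have product $\pi^2/q^2$, so they cannot both be rational. We make the first rational and treat the first sum by part (i) of Corollary 8. We treat the second sum by part (ii), and choose $\alpha$ to balance the costs.

*Proof of Theorem 2.* We may assume that $p$ is large.

**Reductions.** An imprimitive $L$-function is a primitive one multiplied by finitely many factors $1-\chi^*(\ell)\ell^{-s}$. These are elementary and have modulus $2^{O(p)}$. After increasing $p$ by a constant factor, we may assume that $\chi$ is primitive.

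Suppose that $s$ is an integer. It is not a pole, so (6) and the maximum principle bound $L(\cdot,\chi)$ by $2^{O(p\log p)}$ on the disc of radius $1/2$ about $s$. By Cauchy's estimate, for a suitable $p_1=O(p\log p)$ with $p_1>p$, replacing $s$ by $s+2^{-p_1}i$ changes the value by at most $2^{-p-1}$. Replacing $p$ by $p_1$ costs only logarithmic factors. So we may assume that $s\notin\mathbb Z$.

Then $a$ and $a'$ are nonintegers in $\mathbb D_{p+1}$ of modulus at most $p$. Also $|s|,|s-1|\ge2^{-p}$.

**Parameters.** Let $C$ be a large constant, and put
$$p'=\lceil Cp\log p\rceil,\qquad M=\lceil p^{1/21}\rceil,\qquad \alpha=\frac q{\pi M},\qquad c=\frac{\pi^2M}{q^2}.$$
For large $p$ we have $c\ge1$. The second arguments of the incomplete gamma functions in (7) are now $n^2/M$ and $cn^2$.

In the first sum keep the terms with $n\le A$, where $A=\lfloor\sqrt{Mp'}\rfloor$. In the second keep those with $n\le B$, where $B$ is any positive integer with $p'/4\le cB^2\le p'/2$. For large $p$ such a $B$ exists, both $A$ and $B$ are at most $p$, and
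$$A=\tilde O(p^{11/21}),\qquad B=\tilde O(p^{10/21}).$$
In what follows, the constants implied in $2^{O(p\log p)}$ do not depend on $C$.

**Truncation error.** Consider the $n$th term of either sum, with second argument $x$. Then $x\ge n^2/M\ge1/p$, and
$$|n^{-s}|,\ |n^{s-1}|\le n^{p+1}\le(Mx)^p\le(4Mp)^pe^{x/4}.$$
By (5), the term, including any prefactor, has modulus at most $2^{O(p\log p)}e^{-x/4}$. Every discarded term has $x\ge p'/4$. The discarded terms therefore contribute at most
$$2^{O(p\log p)}e^{-p'/32}\sum_{n\ge1}e^{-n^2/(8M)}\le2^{O(p\log p)}e^{-p'/32}.$$

**Rounding error.** For $n\le B$, round $cn^2$ to a real element of $\mathbb D_{p'}$ within $2^{-p'}$. The rounded values lie in $[1/2,p']$. By (5), this changes each incomplete gamma value by at most $p^{p+1}2^{-p'}$.

Compute the $A+B$ incomplete gamma values, their elementary coefficients, $\Pi(s)$ and $\Gamma(a)$ to $p'$ bits. The incomplete gamma values, their coefficients and $\Pi(s)$ all have modulus at most $2^{O(p\log p)}$. So does $1/\Gamma(a)$, by (6). Solving (7) for $L(s,\chi)$ therefore gives a total error of at most
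$$2^{O(p\log p)}\big(2^{-p'}+e^{-p'/32}\big).$$
This is less than $2^{-p}$ when $C$ is large.

**Time.** Apply Corollary 8 with $p'$ in place of $p$. In the first sum, $n^2/M$ lies in $[1/p',p']$ and has numerator and denominator at most $p'^2$. Using part (i) for each term costs
$$O(A\,p^{4/3+\varepsilon})=\tilde O(p^{11/21+28/21+\varepsilon})=\tilde O(p^{13/7+\varepsilon}).$$
For the second sum, one application of part (ii) with $T=B$ costs
$$O(B^{3/4}p^{3/2+\varepsilon})=\tilde O(p^{5/14+21/14+\varepsilon})=\tilde O(p^{13/7+\varepsilon}).$$
The elementary factors and the final arithmetic cost $\tilde O((A+B)p)=\tilde O(p^{32/21})$, and $\Gamma(a)$ costs $O(p^{4/3+\varepsilon})$. Rescaling $\varepsilon$ proves the theorem. ∎

## 6. Derivatives and zeros

*Proof of Corollary 3.* Let $f$ be $\Gamma$ or $L(\cdot,\chi)$, and fix $j$. Uniformly on a compact set without poles,
$$f^{(j)}(s)=\eta^{-j}\sum_{l=0}^j(-1)^{j-l}\binom jl f(s+l\eta)+O(\eta)\qquad(\eta\to0).$$
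Take $\eta=2^{-p-C}$, with $C$ a large integer constant. Then $j+1$ values of $f$ at precision $O(p)$ give $f^{(j)}(s)$ to $p$ bits. Each polygamma function is a polynomial in the quotients $\Gamma^{(j)}/\Gamma$, and $|\Gamma|$ is bounded below on the compact set. This proves the first assertion.

Let $\rho$ be a fixed zero of $L(\cdot,\chi)$, of multiplicity $\mu$. It is a simple zero of $g=L^{(\mu-1)}(\cdot,\chi)$. Start Newton's iteration for $g$ at a fixed dyadic point sufficiently close to $\rho$, and perform every step at precision $p+C$.

Near $\rho$, $|g'|$ is bounded below. The errors therefore satisfy $e_{n+1}\le K(e_n^2+2^{-p-C})$ for a constant $K$ depending only on $g$ and $\rho$. For large $C$, the error is below $2^{-p}$ after $O(\log p)$ steps. Each step costs $O(p^{13/7+\varepsilon})$. ∎

**Scope.** The results are asymptotic. The hidden constants grow rapidly as $\varepsilon\to0$, and we make no claim of practical speed. For fixed algebraic arguments, the earlier specialised algorithms remain faster. We do not know whether $\Gamma$ can be evaluated at arbitrary points in almost linear time, or whether the exponent $3/2$ stated in [BB88] for $\zeta$ can be attained.
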